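\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{fact}[theo]{Fact}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\newcommand{\Qab}{\mathbf{Q}^{\rm ab}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\title{Bogomolov's programme for curves over cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

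\begin{document}

\begin{abstract}
By theorems of Bogomolov--Tschinkel and Pop, the function field of a surface over $\overline{\mathbf F}_p$ is essentially determined by the maximal pro-$\ell$ abelian-by-central quotient of its absolute Galois group. We prove the corresponding statement for arithmetic surfaces: the same quotient determines, functorially, the function field of any curve over the maximal cyclotomic extension of a number field. It is enough to adjoin the roots of unity of $\ell$-power order. The field of constants is recovered as well, although its own pro-$\ell$ Galois group is free.
\end{abstract}

\maketitle

\section{Introduction}

The function field of a curve over a number field is determined by its absolute Galois group, by a theorem of Pop \cite{pop94}. Bogomolov \cite{bog} predicted that for fields of dimension at least two over an algebraically closed field a very small quotient of the Galois group should suffice. To describe it, fix a prime $\ell$. For a field $F$ of characteristic different from $\ell$ containing the group $\mu_{\ell^\infty}$ of all $\ell$-power roots of unity, denote by $F(\ell)$ its maximal pro-$\ell$ extension, and set
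$$
\Pi_F=\Gal(F(\ell)|F),\qquad \Pi^a_F=\Pi_F/[\Pi_F,\Pi_F],\qquad \Pi^c_F=\Pi_F/[\Pi_F,[\Pi_F,\Pi_F]].
$$
Commutator subgroups are taken to be closed, and homomorphisms of profinite groups to be continuous. The first major case of Bogomolov's prediction was established in \cite{bt08}, \cite{bt11} and \cite{pop12}.

\begin{theo}[Bogomolov--Tschinkel, Pop]\label{btp}
Let $F$ and $F'$ be function fields of transcendence degree at least $2$ over algebraic closures of finite fields of characteristic $\neq\ell$. If $\Pi_F^c\cong\Pi_{F'}^c$, then the perfect closures of $F$ and $F'$ are isomorphic.
\end{theo}

The recent preprints \cite{oa1} and \cite{oa2} extend this to arbitrary algebraically closed base fields and to mod $\ell$ coefficients, again in transcendence degree at least $2$. The restriction on the degree is necessary, since $\Pi_F$ is a free pro-$\ell$ group when $F$ is the function field of a curve over an algebraically closed field.

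There is another way to read Theorem \ref{btp}. The smallest fields to which it applies are obtained from a two-dimensional integral scheme of finite type over $\Z$, of positive characteristic, by adjoining all roots of unity to its function field. This raises the question of what happens for the remaining two-dimensional schemes, the arithmetic surfaces. The basic example is the field $\Qab(t)$. Such fields have transcendence degree $1$ and contain no algebraically closed subfield, so none of the above results applies to them. The purpose of this paper is to answer the question for all of them.

\begin{defi}\label{cyc}
A subfield $K\subset\Qbar$ is {\em $\ell$-cyclotomic} if there is a number field $k$ with $k(\mu_{\ell^\infty})\subset K\subset k(\mu_\infty)$, where $\mu_\infty$ is the group of all roots of unity.
\end{defi}

An isomorphism of fields $\theta:F\to F'$ induces an isomorphism $\theta^*:\Pi^a_{F'}\to\Pi^a_F$ which lifts to the groups $\Pi^c$. Our main result is a converse.

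\begin{theo}\label{main}
Let $K$ and $K'$ be $\ell$-cyclotomic fields, and let $F$ and $F'$ be the function fields of smooth projective geometrically connected curves over $K$ and $K'$, respectively. Let $\varphi:\Pi^a_{F'}\to\Pi^a_F$ be induced by an isomorphism $\Pi^c_{F'}\to\Pi^c_F$.

Then there are a unique isomorphism of fields $\theta:F\to F'$ and a unique $\varepsilon\in\Z_\ell^\times$ with $\varphi=\varepsilon\theta^*$.
\end{theo}

No condition is imposed on $\ell$, on the curves or on their Jacobians. Nor is $\varphi$ assumed to be compatible with the Galois groups of $K$ and $K'$. In fact those groups carry no information: an $\ell$-cyclotomic field has $\ell$-cohomological dimension $1$ (\cite{serre}, II.3.3), so $\Pi_K$ is always free of countable rank. Similarly, $\Pi^a_F$ is always a countable product of copies of $\Z_\ell$, so one cannot stop earlier in the lower central series.

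For the whole pro-$\ell$ group the scalar $\varepsilon$ disappears, and we obtain a statement of Neukirch--Uchida type.

\begin{theo}\label{prol}
Let $F$ and $F'$ be as in Theorem \ref{main}. For every isomorphism $\alpha:\Pi_F\to\Pi_{F'}$ there is a unique isomorphism of fields $\Theta:F(\ell)\to F'(\ell)$ such that $\alpha(\sigma)=\Theta\sigma\Theta^{-1}$ for all $\sigma\in\Pi_F$.
\end{theo}

For instance, the outer automorphism group of $\Pi_{\Qab(t)}$ is ${\rm PGL}_2(\Qab)\rtimes\wh\Z^\times$ for every $\ell$. To the best of our knowledge, both theorems are new already for this field.

Let us mention some related work. The detection of valuations from $\Pi^c_F$, initiated in \cite{bog} and \cite{bt02}, was carried out for arbitrary fields containing $\mu_{\ell^\infty}$ by Topaz \cite{topaz}, and we rely on his results. Cadoret and Pirutka \cite{cp} reconstruct function fields over perfect base fields from the discrete multiplicative group and the relation of algebraic dependence, in transcendence degree at least $2$. Over $\Qab$, Hoshi, Mochizuki and Tsujimura \cite{hmt} prove anabelian theorems for the full fundamental groups of configuration spaces of curves of genus $0$. They too use Ribet's finiteness theorem to make Kummer theory work over such a base.\smallskip

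Our proof follows the general plan of Bogomolov--Tschinkel and Pop: one recovers first the divisors, then the multiplicative group inside its $\ell$-adic completion, then the rational subfields, and finally the addition. Their arguments for the middle steps use the fact that Jacobians over $\overline\F_p$ are torsion groups, and the presence of relatively algebraically closed subfields of smaller positive transcendence degree. We have neither at our disposal. We use instead three finiteness theorems concerning roots of unity, due to Ribet, to Ihara--Serre--Tate and to Dvornicich--Zannier. The addition on the constants is then obtained from the triangle inequality.

\section{Preliminaries in Kummer theory}\label{prel}

In this section $K$ is an $\ell$-cyclotomic field and $F$ is the function field of a smooth projective geometrically connected $K$-curve $X$. Our aim is to describe those elements of the $\ell$-adic completion of $F^\times$ that have finitely many zeros and poles.

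For a field $L$ we write $\mu(L)$ for its group of roots of unity, and set
$$
L_\Q=L^\times\otimes\Q,\qquad \wh L=\varprojlim L^\times/L^{\times\ell^n},\qquad \CG_L=\Hom(L^\times,\Z_\ell).
$$
These groups are written additively, and $[x]$ denotes the class of $x\in L^\times$ in either of the first two.

\begin{fact}\label{iwrib} Let $k$ be a number field.

\noindent $a)$ (Iwasawa \cite{iwasawa}) The group $k(\mu_\infty)^\times/\mu_\infty$ is free abelian.

\noindent $b)$ (Ribet \cite{ribet}) For every abelian variety $A$ over $k$, the group $A(k(\mu_\infty))$ has finite torsion subgroup.
\end{fact}

A finite extension of $K$ is again $\ell$-cyclotomic. This applies to the residue field $K(P)$ of a closed point $P\in X$. Moreover, $F^\times/K^\times$ is free, being a subgroup of $\Div(X)$. So if $L$ is one of the fields $K$, $K(P)$, $F$, then $L^\times/\mu(L)$ is free and $\mu(L)$ is $\ell$-divisible. It follows that $\wh L$ is the completion of a free abelian group, that it is the continuous $\Z_\ell$-dual of $\CG_L$, and that there are inclusions
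$$
L_\Q\subset L^\times\otimes\Q_\ell\subset\wh L\otimes\Q.
$$
The map $\wh K\to\wh F$ is split injective, and $\wh K\to\wh{K(P)}$ is injective by a norm argument.

The valuation $\ord_P$ extends to a map $\wh F\to\Z_\ell$ whose kernel is the completion of $\mathcal O_{X,P}^\times$. Thus an element $z\in\wh F$ with $\ord_P(z)=0$ has a {\em value} $z(P)\in\wh{K(P)}$. We extend orders and values to $\wh F\otimes\Q$ by linearity.

\begin{prop}\label{support}
Let $z\in\wh F$.

\noindent $a)$ If $\ord_P(z)=0$ for all closed points $P$, then $z\in\wh K$.

\noindent $b)$ If $\ord_P(z)=0$ for all but finitely many $P$, then $z\in\wh K+F^\times\otimes\Z_\ell$.
\end{prop}

\begin{proof}
The group $\Pic^0(X)$ embeds in $J(K)$, where $J$ is the Jacobian of $X$. By Fact \ref{iwrib} $b)$ the torsion subgroup of $J(K)$ is finite, say of order $m$. In view of the exact sequence
$$
0\to F^\times/K^\times\to\Div(X)\to\Pic(X)\to 0,
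$$
the kernel of the map from $\wh F/\wh K$ to the completion of $\Div(X)$ is the $\ell$-adic Tate module of $\Pic(X)$. This module is zero, whence $a)$.

For $b)$, let $\Div_S$ be the group of divisors supported on the finite set $S$ where $z$ has nonzero order. Let $M_0$ be its image in $\Pic(X)$, and let $M\subset\Pic(X)$ be the group of elements having a nonzero integer multiple in $M_0$. We claim that $M$ is finitely generated. Enlarging the number field $k\subset K$ of Definition \ref{cyc}, we may assume that $J$ is defined over $k$ and that $M_0\cap\Pic^0(X)\subset J(k)$. For $e\in M\cap\Pic^0(X)$ and $\sigma\in\Gal(K|k)$ the point $\sigma e-e$ is torsion, so $me\in J(k)$. The claim now follows from the Mordell--Weil theorem.

Since $\Pic(X)/M$ is torsion free, the maps $M/\ell^n\to\Pic(X)/\ell^n$ are injective. Hence $M\otimes\Z_\ell$ embeds in the completion of $\Pic(X)$. The divisor of $z$ lies in $\Div_S\otimes\Z_\ell$ and has trivial image in this completion, so it has trivial image in $M\otimes\Z_\ell$. By flatness of $\Z_\ell$ it is a $\Z_\ell$-linear combination of principal divisors. We conclude by $a)$.
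\end{proof}

We shall often know a map or a subfield only up to roots of unity. The following lemma removes the ambiguity.

\begin{lem}\label{rigid}
Let $\Omega$ be a field of characteristic $0$.

\noindent $a)$ Two field embeddings $\rho_1,\rho_2:L\to\Omega$ inducing the same map $L_\Q\to\Omega_\Q$ are equal.

\noindent $b)$ Two subfields $L,L'\subset\Omega$ with $L_\Q=L'_\Q$ are equal.
\end{lem}

\begin{proof}
Suppose $\rho_1(y)\neq\rho_2(y)$. Then the quotients $(n+\rho_1(y))/(n+\rho_2(y))$ for $n\in\Z$ are distinct roots of unity in the finitely generated field $\Q(\rho_1(y),\rho_2(y))$, which is impossible. This proves $a)$. In $b)$, every element of $L$ has a power in $L'$. So $LL'$ is algebraic over $L'$, and by $a)$ each of its $L'$-embeddings in $\overline\Omega$ fixes $L$. Thus $L\subset L'$, and equality follows by symmetry.
\end{proof}

\section{Commuting pairs and closed points}\label{local}

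In this section we show that $\Pi^c_F$ determines the closed points of $X$. We first recall the general theory.

Let $L$ be any field. Two elements $f,g\in\CG_L$ form an {\em alternating pair} if
$$
f(x)g(1-x)=f(1-x)g(x)\qquad\text{for all }x\in L\setminus\{0,1\}.
$$
For fixed $f$, the elements $g$ with this property form a $\Z_\ell$-submodule $C(f)$. For a valuation $v$ of $L$, with value group $vL$ and residue field $Lv$, let $I_v\subset\CG_L$ be the annihilator of the units and $D_v\supset I_v$ the annihilator of the principal units. Then $I_v=\Hom(vL,\Z_\ell)$, and $D_v/I_v$ embeds in $\CG_{Lv}$. The image in $\CG_{Lv}$ of an alternating pair of elements of $D_v$ is alternating, as one sees by lifting $x$.

\begin{fact}\label{cpairs} The following statements are proven in \cite{topaz}, where alternating pairs are called C-pairs. They generalize results of \cite{bt02}.

\noindent $a)$ Assume ${\rm char}(L)\neq\ell$ and $\mu_{\ell^\infty}\subset L$. Choose an isomorphism $\Z_\ell(1)\cong\Z_\ell$ and identify $\Pi^a_L$ with $\CG_L$ by Kummer theory. Then two elements of $\Pi_L^a$ have commuting lifts in $\Pi^c_L$ if and only if they form an alternating pair.

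\noindent $b)$ For arbitrary $L$, a pair $f,g\in\CG_L$ is alternating if and only if there is a (possibly trivial) valuation $v$ of $L$ such that $f,g\in D_v$ and the image of $\Z_\ell f+\Z_\ell g$ in $D_v/I_v$ is a cyclic $\Z_\ell$-module.
\end{fact}

Now let $F=K(X)$ be as in Section \ref{prel}. By Abhyankar's inequality, a nontrivial valuation $v$ of $F$ is of one of three types.
\begin{enumerate}
\item It is trivial on $K$. Then it is attached to a closed point $P$, and we write $I_P$, $D_P$ for $I_v$, $D_v$. Here $I_P=\Z_\ell\ord_P$, and $D_P/I_P=\CG_{K(P)}$ has infinite rank.
\item Its residue field has transcendence degree $1$ over some $\F_p$. Then $vK$ and $vF$ both have rational rank $1$.
\item Its residue field is algebraic over some $\F_p$. Then $\CG_{Fv}=0$, and $D_v=I_v$ has rank at most $2$.
\end{enumerate}

Denote by $\Sigma_F$ the set of nonzero $f\in\CG_F$ for which $C(f)$ has rank at least $3$.

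\begin{lem}\label{sigma}
Every $f\in\Sigma_F$ lies in $I_u$ for a unique valuation $u$ of type $(1)$ or $(2)$, and $C(f)=D_u$. Conversely, all nonzero elements of the groups $I_P$ lie in $\Sigma_F$.
\end{lem}

\begin{proof}
If $f\in I_u$, then $D_u\subset C(f)$ by Fact \ref{cpairs} $b)$. This gives the last statement.

If $u$ and $u'$ are distinct valuations of rank $1$, their principal units together generate $F^\times$ by the approximation theorem. Hence $D_u\cap D_{u'}=0$.

Now let $f\in\Sigma_F$, and let $g\in C(f)$ be linearly independent of $f$. The valuation $v$ provided by Fact \ref{cpairs} $b)$ is then nontrivial. It has finite rank, so it has a coarsening $u$ of rank $1$, and $f,g\in D_v\subset D_u$. By the previous paragraph $u$ depends only on $f$. Elements linearly dependent on $f$ also lie in $D_u$, so $C(f)\subset D_u$. In particular $u$ is not of type $(3)$, and $I_u$ has rank at most $1$.

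It remains to see that $f\in I_u$. Otherwise its image $\bar f\in\CG_{Fu}$ is nonzero, and $C(\bar f)$ has rank at least $2$. By Fact \ref{cpairs} $b)$ there is then a nontrivial valuation $w$ of $Fu$ such that $D_w$ has rank at least $2$. But $Fu$ is algebraic over $\Q$ or has transcendence degree $1$ over $\F_p$. So $w$ has rational rank $1$ and its residue field is algebraic over a finite field. Hence $D_w=I_w$ has rank at most $1$, a contradiction.
\end{proof}

To tell the first two types apart we use global units. Let $E_F\subset\wh F$ be the subgroup annihilated by all elements of $\Sigma_F$.

\begin{lem}\label{horizontal}
An element $f\in\Sigma_F$ lies in one of the groups $I_P$ if and only if $C(f)$ does not annihilate $E_F$.
\end{lem}

\begin{proof}
By Dirichlet's theorem $K$ contains an algebraic unit $\eta$ of infinite order. It is a unit for every valuation, so $[\eta]\in E_F$ by Lemma \ref{sigma}. Its image in $\wh{K(P)}$ is nonzero, so $D_P$ does not annihilate it.

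Suppose on the other hand that $f\in I_u$ with $u$ of type $(2)$. The residue field $Ku$ is algebraic over $\F_p$. Therefore the restrictions to $K^\times$ of the elements of $D_u$ lie in $\Hom(uK,\Z_\ell)$, which has rank at most $1$. The restriction of $f$ is nonzero, as $uF/uK$ is torsion. So on $\wh K$ every element of $D_u$ agrees with a $\Q_\ell$-multiple of $f$. Now $E_F\subset\wh K$ by Proposition \ref{support} $a)$, and $f$ annihilates $E_F$. Hence so does $D_u=C(f)$.
\end{proof}

From now on we work in the situation of Theorem \ref{main}, with $F=K(X)$ and $F'=K'(X')$. We regard $\varphi$ as an isomorphism $\CG_{F'}\to\CG_F$. Its dual is an isomorphism $\wh F\to\wh{F'}$, which we extend to a $\Q_\ell$-linear isomorphism
$$
\Phi:\wh F\otimes\Q\to\wh{F'}\otimes\Q .
$$

\begin{prop}\label{points}
There is a bijection $P\mapsto P'$ between the closed points of $X$ and those of $X'$ with the following properties.
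\begin{enumerate}
\item[\rm (A)] The map $\ord_{P'}\circ\,\Phi$ is a nonzero multiple of $\ord_P$.
\item[\rm (B)] We have $\Phi(\wh K\otimes\Q)=\wh{K'}\otimes\Q$.
\item[\rm (C)] Let $z\in\wh F\otimes\Q$ satisfy $\ord_P(z)=0$, and let $c\in\wh K\otimes\Q$. Then $z(P)=c$ if and only if $\Phi(z)(P')=\Phi(c)$.
\end{enumerate}
\end{prop}

\begin{proof}
By Fact \ref{cpairs} $a)$, both $\varphi$ and its inverse preserve alternating pairs. The two lemmas above therefore yield a bijection with $\varphi(I_{P'})=I_P$ and $\varphi(D_{P'})=D_P$. The first equality is (A), and (B) follows from it by Proposition \ref{support} $a)$. Finally, $z(P)=c$ holds exactly when $D_P$ annihilates $z-c$, so the second equality gives (C).
\end{proof}

These three properties are all we shall use in constructing $\theta$. They are symmetric in $F$ and $F'$, and they persist when $\Phi$ is multiplied by an element of $\Q_\ell^\times$.

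\section{Torsion points and rationality}\label{rational}

By property (C), the map $\Phi$ keeps track of the points where a function takes a root of unity as its value. In this section we use these points to recover first $F_\Q$ and then the rational subfields of $F$. We need two Diophantine results.

\begin{fact}\label{dioph} ${}$

\noindent $a)$ (Ihara, Serre, Tate; see \cite{lang}) Let $g_1$, $g_2$ be nonzero rational functions on an irreducible curve over $\Qbar$. If there are infinitely many points where both take values in $\mu_\infty$, then $g_1^ag_2^b=1$ for some integers $a$, $b$, not both zero.

\noindent $b)$ (Dvornicich--Zannier \cite{dz}, Corollary 1) Let $L=k(\mu_\infty)$ for a number field $k$. Let $G\in L[T,Y]$ have positive degree in $Y$, and assume that $G(T^m,Y)$ is irreducible over $L$ for all $m>0$. Then $G(\zeta,Y)$ is irreducible over $L$ for all but finitely many $\zeta\in\mu_\infty$.
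\end{fact}

\begin{prop}\label{lattice}
There exists $\lambda\in\Q_\ell^\times$ such that $\Phi(F_\Q)=\lambda F'_\Q$.
\end{prop}

\begin{proof}
Let $x\in F\setminus K$. There are infinitely many closed points $P$ where $x(P)$ is a root of unity. By (C), the element $\Phi[x]$ has value $0$ at each of the corresponding points $P'$.

By (A) and Proposition \ref{support} $b)$ we may write $\Phi[x]=c+w$ with $c\in\wh{K'}\otimes\Q$ and $w\in F'^\times\otimes\Q_\ell$. Evaluate at one of our points $P'$ where the finitely many functions occurring in $w$ are units. We find $c=-w(P')\in K'(P')^\times\otimes\Q_\ell$, and taking the norm gives $c\in K'^\times\otimes\Q_\ell$. Hence
$$
\Phi[x]=\lambda_1[g_1]+\dots+\lambda_n[g_n]\qquad(\lambda_i\in\Q_\ell,\ g_i\in F'^\times).
$$
Choose $n$ minimal. Then the $\lambda_i$ are linearly independent over $\Q$, and so are the $[g_i]$. For infinitely many $P'$ we have $\sum\lambda_i[g_i(P')]=0$ in $K'(P')_\Q\otimes_\Q\Q_\ell$. By the independence of the $\lambda_i$, all the $g_i(P')$ are then roots of unity. By the independence of the $[g_i]$ and Fact \ref{dioph} $a)$, this forces $n=1$.

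Thus $\Phi[x]=\lambda_x[g_x]$ for every nonconstant $x$. Suppose $x$ and $y$ are multiplicatively independent modulo $K^\times$. Then $[g_x]$ and $[g_y]$ are linearly independent, and the equality $\lambda_x[g_x]+\lambda_y[g_y]=\lambda_{xy}[g_{xy}]$ implies $\lambda_x/\lambda_y\in\Q$. Any two nonconstant functions can be compared in this way with a third. Since the nonconstant functions generate $F^\times$, we obtain $\Phi(F_\Q)\subset\lambda F'_\Q$ for some $\lambda$. Symmetrically, $\Phi^{-1}(F'_\Q)\subset\lambda'F_\Q$ for some $\lambda'$. Then $\lambda\lambda'\in\Q^\times$, and both inclusions are equalities.
\end{proof}

We replace $\Phi$ by $\lambda^{-1}\Phi$. It now maps $F_\Q$ onto $F'_\Q$, and by (A) it maps $K_\Q$ onto $K'_\Q$.

Call a nonconstant function {\em primitive} if its class modulo constants is not a proper power. Such a function is not a proper power over $\Qbar$ either, since a divisor that becomes principal over $\Qbar$ is principal by Hilbert's Theorem 90.

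\begin{lem}\label{fibres}
Let $f\in F'$ be primitive and let $\gamma\in\Qbar^\times$. For all but finitely many $\zeta\in\mu_\infty$, the points $p\in X'(\Qbar)$ with $f(p)=\gamma\zeta$ are all conjugate over $K'$.
\end{lem}

\begin{proof}
Set $L=K'(\gamma,\mu_\infty)$ and $t=f/\gamma$. Write $L(X')=L(t,y)$ with $y$ integral over $L[t]$, and let $G(t,Y)$ be the minimal polynomial of $y$. As $t$ is not a proper power in $L(X')$, Kummer theory shows that $L(X')\otimes_{L(t)}L(t^{1/m})$ is a field for each $m$. This means that $G(T^m,Y)$ is irreducible. For all but finitely many $\zeta$, the function $y$ identifies the fibre of $t$ above $\zeta$ with the set of roots of $G(\zeta,Y)$. So the lemma follows from Fact \ref{dioph} $b)$.
\end{proof}

We say that primitive functions $x\in F$ and $f\in F'$ {\em correspond} if
\begin{equation}\label{corr}
\Phi[x]=r[f]+c\qquad\text{for some } r\in\Q^\times,\ c\in K'_\Q.
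\end{equation}
This relation is symmetric in the two fields. Every primitive $x$ corresponds to some $f$, because $F'^\times/K'^\times$ is free.

\begin{prop}\label{subfields}
If $x$ and $f$ correspond, then $\Phi(K(x)_\Q)=K'(f)_\Q$.
\end{prop}

\begin{proof}
By symmetry it suffices to prove one inclusion. Let $h\in K(x)^\times$, and choose $g\in F'^\times$ such that $[g]$ is a positive integer multiple of $\Phi[h]$. We must show that a power of $g$ lies in $K'(f)$.

For $a=1,2$ choose $\gamma_a\in\Qbar^\times$ with $[\gamma_a]=(\Phi[a]-c)/r$, where $r$ and $c$ are as in (\ref{corr}). Note that $[\gamma_1]\neq[\gamma_2]$. There are infinitely many closed points $P$ with $x(P)\in a\mu(K)$. For all but finitely many of them $h(P)$ is an element of $K^\times$, and (C) gives
$$
[f(P')]=[\gamma_a],\qquad [g(P')]\in K'_\Q .
$$
By the first relation, a geometric point above $P'$ lies in a fibre $f^{-1}(\gamma_a\zeta)$ with $\zeta\in\mu_\infty$. By Lemma \ref{fibres}, again with finitely many exceptions, this whole fibre lies above $P'$. By the second relation a power of $g(P')$ lies in $K'$, so the values of $g$ at two geometric points above $P'$ differ by a root of unity. To sum up, for infinitely many $\zeta\in\mu_\infty$ we have
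\begin{equation}\label{ratio}
g(p_1)/g(p_2)\in\mu_\infty\qquad\text{for all }p_1,p_2\in f^{-1}(\gamma_a\zeta).
\end{equation}

Form the fibre product $X'\times_{\PP^1}X'$ over $\Qbar$ by means of $f$, and let $W$ be one of its irreducible components. It is a curve that surjects onto $\PP^1$. On $W$ we have the nonconstant function $f$ and the function $q=(g\circ{\rm pr}_1)/(g\circ{\rm pr}_2)$. By (\ref{ratio}) and Fact \ref{dioph} $a)$, the functions $q$ and $f/\gamma_a$ are multiplicatively dependent. Hence
$$
[q]=s_1([f]-[\gamma_1])=s_2([f]-[\gamma_2])
$$
for some $s_1,s_2\in\Q$. As $f$ is nonconstant we have $s_1=s_2$, and as $[\gamma_1]\neq[\gamma_2]$ this number is $0$. So $q$ is a constant root of unity on each $W$. Consequently some power of $g$ is constant on the general fibre of $f$, and therefore lies in $\Qbar(f)\cap F'=K'(f)$.
\end{proof}

\section{Proofs of the reconstruction theorems}

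It remains to recover the addition. Call $x\in F\setminus K$ {\em general} if there are closed points $P_0$, $P_1$, $P_\infty$ of $X$ with
$$
\dv(x)=P_0-P_\infty,\qquad\dv(1-x)=P_1-P_\infty.
$$
The field $K$ is Hilbertian, being an abelian extension of a number field (\cite{fj}, Theorem 16.11.3). So each nonconstant $y\in F$ has reduced irreducible fibres above infinitely many points of $\PP^1(K)$. Moving three of them to $0$, $1$, $\infty$, we see that $K(y)=K(x)$ for some general $x$.

\begin{lem}\label{tripod}
For every general $x$ there exist $r\in\Q^\times$ and a function $f$ corresponding to $x$ such that
$$
\Phi[x]=r[f],\qquad\Phi[1-x]=r[1-f].
$$
\end{lem}

\begin{proof}
Both $x$ and $1-x$ are primitive. Write $\Phi[x]=r[f]+c$ and $\Phi[1-x]=s[g]+d$ as in (\ref{corr}). Proposition \ref{subfields} and Lemma \ref{rigid} $b)$ give $K'(f)=K'(g)$.

By (A), the divisor of $f$ has support $\{P_0',P'_\infty\}$ and that of $g$ has support $\{P'_1,P'_\infty\}$. Inverting $f$ or $g$ if necessary, we may assume that both have their pole at $P'_\infty$. Then $g$ is a polynomial of degree $1$ in $f$, with nonzero constant term since $P_0'\neq P_1'$. After multiplying $f$ and $g$ by constants we may assume $g=1-f$. Comparing orders at $P'_\infty$ gives $r=s$. Applying (C) at $P_1$ gives $c=0$, and applying it at $P_0$ gives $d=0$.
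\end{proof}

One such function is enough to reconstruct the field of constants. The idea of recognizing a number $b$ from the Kummer classes of $b$ and $1-b$ goes back to Nakamura \cite{nak}. Here it has to be combined with Ostrowski's theorem, because no identification of the constant fields is given in advance. We fix an embedding $\Qbar\subset\C$.

\begin{prop}\label{constants}
Let $x$, $f$ and $r$ be as in Lemma \ref{tripod}. There is an isomorphism of fields $\tau:K\to K'$ such that
$$
\Phi[a]=r[\tau(a)]\quad(a\in K^\times),\qquad\Phi[x-a]=r[f-\tau(a)]\quad(a\in K).
$$
\end{prop}

\begin{proof}
Let $\psi:K_\Q\to K'_\Q$ be the restriction of $r^{-1}\Phi$. Given $b\in K\setminus\{0,1\}$, choose a closed point $P$ with $x(P)=b$, and let $b'\in\Qbar$ be the value of $f$ at a geometric point above $P'$. By (C) we have
\begin{equation}\label{pair}
\psi[b]=[b'],\qquad\psi[1-b]=[1-b'].
\end{equation}
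By symmetry, $\psi^{-1}$ has the analogous property.

An absolute value on $K$ is the same thing as a homomorphism $N:K_\Q\to\R_{>0}$ satisfying $N[1-b]\leq 1+N[b]$ for all $b\neq 0,1$. Every absolute value $N'$ on $K'$ extends to $\Qbar$, so (\ref{pair}) shows that $N'\circ\psi$ is an absolute value on $K$. Thus $\psi$ induces a bijection between the absolute values of $K'$ and those of $K$, compatible with raising to real powers.

By Ostrowski's theorem an archimedean absolute value is of the form $|\tau(\cdot)|^t$, with $\tau$ an embedding in $\C$ and $0<t\leq 1$. All positive powers of a nonarchimedean or trivial absolute value are absolute values. So the absolute values $|\tau(\cdot)|$ are exactly those of which no power with exponent $>1$ is an absolute value. This property is preserved by our bijection. Starting from the usual absolute value on $K'\subset\C$, we obtain an embedding $\tau:K\to\Qbar\subset\C$ such that in (\ref{pair}) we always have
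$$
|b'|=|\tau(b)|,\qquad|1-b'|=|1-\tau(b)|.
$$
A complex number is determined up to conjugation by its distances from $0$ and $1$. Hence
\begin{equation}\label{conj}
b'=\tau(b)\quad\text{or}\quad b'=\overline{\tau(b)}.
\end{equation}
It follows that $K^\times$ is the union of the subgroup where $\psi[b]=[\tau(b)]$ and the subgroup where $\psi[b]=[\overline{\tau(b)}]$. No group is a union of two proper subgroups. So, after replacing $\tau$ by $\bar\tau$ if necessary, $\psi$ is induced by $\tau$. Then $\tau(K)_\Q=K'_\Q$, and $\tau(K)=K'$ by Lemma \ref{rigid} $b)$.

Now let $a\in K$. By Proposition \ref{subfields}, some positive integer multiple of
$$
r^{-1}\Phi[x-a]-[f-\tau(a)]
$$
equals $[R(f)]$ with $R\in K'(T)^\times$. Take for $b$ a large integer. Then $b'=b$ by (\ref{conj}), and by (C) the displayed element has value $\psi[b-a]-[b-\tau(a)]=0$ at $P'$. So $R(b)$ is a root of unity for all large integers $b$. These values lie in a fixed number field, so there are only finitely many of them. Hence $R$ is a constant root of unity, and the displayed element is $0$.
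\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
In Proposition \ref{constants} we have $\Phi[2]=r[2]$, so $r$ does not depend on $x$. By Lemma \ref{rigid} $a)$ neither does $\tau$. We rescale $\Phi$ once more so that $r=1$.

We claim that for each $y\in F\setminus K$ there is a unique $\theta(y)\in F'\setminus K'$ with
\begin{equation}\label{theta}
\Phi[y-a]=[\theta(y)-\tau(a)]\qquad\text{for all }a\in K.
\end{equation}
Write $y=M(x)$ with $x$ general and $M\in{\rm PGL}_2(K)$. By Proposition \ref{constants}, the function $\tau(M)(f)$ satisfies (\ref{theta}). If $y_1$ and $y_2$ are two solutions, then $y_2=\xi y_1$ and $y_2-1=\xi'(y_1-1)$ with roots of unity $\xi,\xi'$. As $y_1$ is nonconstant, this forces $\xi=\xi'=1$.

Setting $\theta=\tau$ on $K$, we obtain a map $\theta:F\to F'$ satisfying
\begin{equation}\label{basic}
\Phi[y]=[\theta(y)]\quad(y\neq0),\qquad\theta(y+a)=\theta(y)+\theta(a)\quad(a\in K).
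\end{equation}
In particular $\theta$ is multiplicative up to roots of unity. Writing $y+w=y(1+w/y)$, we deduce that for $y\neq 0$ and $w/y\notin K$
\begin{equation}\label{sum}
\theta(y+w)=\xi_1\theta(y)+\xi_2\theta(w)\qquad\text{with }\xi_1,\xi_2\in\mu(K').
\end{equation}

We now show that $\theta$ is additive, by the argument familiar from the fundamental theorem of projective geometry. Assume first that $\theta(w)\notin K'+K'\theta(y)$. We claim that $\theta(y+w)=\theta(y)+\theta(w)$. For $y\in K$ this is part of (\ref{basic}). Otherwise $1$, $\theta(y)$, $\theta(w)$ are linearly independent over $K'$. Then (\ref{sum}) applies to each of the pairs $(y,w)$, $(y+1,w)$ and $(y,w+1)$. The first two give
$$
\xi_1\theta(y)+\xi_2\theta(w)+1=\theta(y+1+w)=\xi_3(\theta(y)+1)+\xi_4\theta(w),
$$
whence $\xi_1=\xi_3=1$. The third pair gives $\xi_2=1$ in the same way.

For arbitrary $y,z\in F$, choose $w$ such that $\theta(w)$ lies outside the $K'$-span of $1$, $\theta(y)$, $\theta(z)$, $\theta(y+z)$. This is possible because by (A) we can make $\theta(w)$ have a pole at any given point. Using the claim three times, we find
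$$
\theta(y+z)+\theta(w)=\theta(y+z+w)=\theta(y)+\theta(z+w)=\theta(y)+\theta(z)+\theta(w).
$$

For multiplicativity, let $y\neq 0$ and $z\notin K$. There are roots of unity $\xi,\xi'$ with $\theta(yz)=\xi\theta(y)\theta(z)$ and $\theta(y(z+1))=\xi'\theta(y)(\theta(z)+1)$. Additivity gives $\xi\theta(z)+1=\xi'(\theta(z)+1)$, so $\xi=1$. As $\theta$ is also multiplicative on $K$, it is an embedding of fields. We have $\theta(F)_\Q=F'_\Q$, so it is an isomorphism by Lemma \ref{rigid} $b)$.

Let $\wh\theta:\wh F\to\wh{F'}$ be the induced isomorphism. Undoing the two rescalings, we see that the dual of $\varphi$ agrees with $\varepsilon\wh\theta$ on the image of $F^\times$ for some $\varepsilon\in\Q_\ell^\times$. By continuity they agree on $\wh F$. Both the dual of $\varphi$ and $\wh\theta$ map $\wh F$ onto $\wh{F'}$, so $\varepsilon\in\Z_\ell^\times$. The dual of $\theta^*$ differs from $\wh\theta$ by an $\ell$-adic unit coming from the action of $\theta$ on $\Z_\ell(1)$. This proves existence.

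For uniqueness, suppose $\varepsilon_1\wh\theta_1=\varepsilon_2\wh\theta_2$. Evaluating at $[2]$ gives $\varepsilon_1=\varepsilon_2$, and then $\theta_1=\theta_2$ by Lemma \ref{rigid} $a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prol}]
Let $E|F$ be a finite Galois subextension of $F(\ell)$, and let $E'|F'$ correspond to it under $\alpha$. Both $E$ and $E'$ are function fields of curves over $\ell$-cyclotomic fields, and $\alpha$ restricts to an isomorphism $\Pi_E\to\Pi_{E'}$. By Kummer theory it induces an isomorphism $\Phi_E:\wh E\to\wh{E'}$. By Theorem \ref{main} we have $\Phi_E=\varepsilon_E\wh\theta_E$ for a field isomorphism $\theta_E:E\to E'$.

The maps $\Phi_E$ are compatible with inclusions of fields, and they satisfy $\Phi_E\circ\sigma=\alpha(\sigma)\circ\Phi_E$ for $\sigma\in\Pi_F$. Evaluating at $[2]$ shows that $\varepsilon_E$ is independent of $E$. Lemma \ref{rigid} $a)$ then shows that the $\theta_E$ are compatible with inclusions and satisfy $\theta_E\circ\sigma=\alpha(\sigma)\circ\theta_E$. Their union is the required $\Theta$.

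Any other solution maps each $E$ onto $E'$ and induces $\Phi_E$ up to a unit. So it restricts to $\theta_E$, by the uniqueness statement of Theorem \ref{main}.
\end{proof}

\begin{rema}
The argument does not cover the maximal abelian extension of an arbitrary number field. If $J$ has complex multiplication, its torsion points may all be defined over such a field, and then Proposition \ref{support} $a)$ is false. We do not know whether Theorem \ref{main} holds in that setting.
\end{rema}

\end{document}
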